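\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\bP{\mathbb P}
\def\cC{\mathcal C}
\def\cN{\mathcal N}
\def\M{\mathfrak M}
\def\I{\mathfrak i}
\def\ov#1{\overline{#1}}
\def\wt#1{\widetilde{#1}}
\def\Mp{\ov\M{}'}
\def\lra{\longrightarrow}
\def\ep{\epsilon}
\def\om{\omega}
\def\Si{\Sigma}
\def\dpl{\delta^{\rm pl}}
\def\gpl{g^{\rm pl}}
\def\Deg{\textnormal{Deg}}
\def\ind{\textnormal{ind}}
\def\dist{\textnormal{dist}}
\def\Proof{{\it Proof:} }
\def\qed{\hfill$\square$}

\begin{document}

\title{A Compactness Theorem and a Sharp Adjunction Inequality\\
for Pseudo-Holomorphic Maps of Arbitrary Genus}
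\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
For every compact almost K\"ahler manifold and every genus $g$, we describe a natural
closed subspace of the moduli space of stable genus-$g$ maps.
It contains all maps with smooth domains and is Zinger's main component if $g=1$.
The new condition is an adjunction inequality, valid in all dimensions:
a contracted curve of genus $h$ joining $m$ branches can appear in a limit only if
$h+m-1$ is at most the $\delta$-invariant of a generic plane projection of these branches.
The inequality is attained for every Lipschitz type of curve singularity.
It holds for $C^0$-continuous, $C^1$-bounded families of almost complex structures
and fails for H\"older families.
It also determines, to leading order for each multiplicity,
how much arithmetic genus a limit must retain.
\end{abstract}

\tableofcontents

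\section{Introduction}

\subsection{Background and Motivation}

Let $(X,\om)$ be a compact symplectic manifold, $J$ an $\om$-tame almost complex structure,
and $A\in H_2(X;\Z)$ a nonzero class.
If $g\ge1$, the moduli space $\ov\M_{g,k}(X,A;J)$ of stable $J$-holomorphic maps is typically
much larger than the closure of the space $\M^0_{g,k}(X,A;J)$ of maps with smooth domains.
The reason is that a constant map from a curve of any genus can be attached anywhere to a map of lower genus.
A {\tt ghost} of a stable map $[\Si,u]$ is a connected component of the union
of the irreducible components of $\Si$ on which $u$ is constant.
We would like to know which ghosts can arise in limits.

Zinger \cite{Z1} settled this for $g=1$.
He considered the maps for which the derivatives at the nodes of a genus-one ghost,
if there is one, are linearly dependent.
By \cite[Theorem~1.2]{Z1}, these maps form a compact space, even if $J$ varies in a $C^1$-continuous family.
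Niu \cite{Ni} obtained a genus-two analogue.
In arbitrary genus, Doan--Walpuski \cite{DW} and Ekholm--Shende \cite{ES} showed that a ghost
attached at one or two points forces a critical point or a tangency.
For projective targets, Rezaee--Swaminathan \cite{RS} found a first-order obstruction
for any number of attaching points.
These all-genus conditions involve only first derivatives.
They do not bound the genus of a ghost attached at an ordinary cusp, for example.
The all-genus reduced invariants of Xu \cite{Xu} are defined without analyzing limits.

If $J$ is fixed and integrable, a ghost of genus $h$ joining $m$ branches can arise only if
the singularity formed by these branches has $\delta$-invariant at least $h+m-1$;
see \cite{Va} for the case of surfaces.
In real dimension four, the same follows for any $J$ from the adjunction formula \cite{Mc,MW}.
A question of Ruan and Tian \cite{RT}, discussed in \cite{Z2}, asks in general for a natural compactification
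by maps whose images have arithmetic genus at least~$g$.

In this paper, we extend \cite[Theorem~1.2]{Z1} to all genera and weaken its assumption on the family.
The main step is an adjunction inequality which holds in every dimension.
In it, the $\delta$-invariant of the singularity is replaced by that of its generic projection to a plane.
With arithmetic genus computed in this way, we obtain a compactification of the kind requested by Ruan and Tian.

The proof counts the apparent double points of a generic projection.
They can be of either sign if $J$ is not integrable, and we show that their signed number is nevertheless nonnegative.
For this we integrate, over the product of the domain with itself,
the square of a two-form which is nonnegative on complex lines.
This device appears in the work of Zhang \cite{Zh}, who used it to bound the genus of a closed simple curve
by its area, with a constant depending on the target.
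We obtain an exact local inequality by choosing the form so that the main part of its square is a Thom form.
The main term is then an integer, while the error tends to zero.

\subsection{Compactness Theorem}

Each almost complex structure in this paper is smooth.
A {\tt germ} in $(X,J)$ at $y$ is a tuple $u=(u_1,\ldots,u_m)$ of germs of nonconstant
$J$-holomorphic maps $(\C,0)\lra(X,y)$.
We view it as a single map on a disjoint union of $m$ discs.
Its {\tt multiplicity} $d$ is the sum of the vanishing orders of the branches~$u_i$.
It is {\tt simple} if it is injective outside of the origins.

Identify a neighborhood of $y$ with a neighborhood of $0$ in $T_yX$ by a chart
whose differential at $y$ is the identity.
A {\tt model} for $u$ is a holomorphic germ $v$ at $0$ in the complex vector space $(T_yX,J)$ such that,
after an orientation-preserving $C^1$-reparametrization of the discs,
\begin{equation}\label{model_e}
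u(q)-u(p)=v(q)-v(p)+o\big(|v(q)-v(p)|\big)
\end{equation}
as $p$ and $q$ approach the origins, in the same disc or in different ones.
This condition does not depend on the chart.
By the theorem of Micallef and White \cite[Theorems~6.1, 6.2]{MW}, \cite[Theorem~E.1.1]{McSa},
there are $C^1$-charts on $X$ and on the discs, with complex-linear differentials at their centers,
in which all branches of $u$ are polynomials.
Thus, every germ has a model.
If $v$ is a simple holomorphic germ, $\delta(v)$ denotes the codimension in $\bigoplus_i\C\{z_i\}$
of the ring of pullbacks of holomorphic functions by~$v$.

\begin{dfn}\label{delta_dfn}
The {\tt planar $\delta$-invariant} of a simple germ $u$ is $\dpl(u)=\delta(\pi\circ v)$,
where $v$ is a model for $u$ and $\pi\!:T_yX\lra\C^2$ is a generic complex-linear map.
If $u$ is not simple, $\dpl(u)=\infty$.
\end{dfn}

By Lemma~\ref{deg_lmm}, this number is independent of the choices.
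It is $1$ for an ordinary cusp and $\binom m2$ for $m$ immersed branches with distinct tangent lines.
If $\cC$ is a ghost of a nonconstant map $u$, let $g(\cC)$ be its arithmetic genus
and $m(\cC)$ the number of nodes joining it to the rest of the domain.
We denote by $u_{\cC}$ the germ formed by the nonconstant branches at these nodes.

\begin{dfn}\label{main_dfn}
The subspace $\Mp_{g,k}(X,A;J)$ of $\ov\M_{g,k}(X,A;J)$ consists of the stable maps $[\Si,u]$
such that, for every ghost $\cC$,\\
${}\quad$ (a) $g(\cC)+m(\cC)-1\le\dpl(u_{\cC})$, and\\
${}\quad$ (b) if $g(\cC)\ge1$, the derivatives of the branches of $u_{\cC}$ at the origins
are $\C$-linearly dependent.
\end{dfn}

A holomorphic germ with $m$ branches has $\delta\ge m-1$, with equality only if
the derivatives of its branches are independent.
Thus, there is no condition on ghosts of genus zero, and (b) implies (a) for ghosts of genus one.
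It follows that $\Mp_{1,k}(X,A;J)$ is the space $\ov\M{}^0_{1,k}(X,A;J)$ of \cite[Definition~1.1]{Z1}.
In every genus, $\Mp_{g,k}(X,A;J)$ contains $\M^0_{g,k}(X,A;J)$ and has the naturality properties
(P1) and (P2) of \cite{Z1}: membership in it is not affected by embedding $X$ as an almost complex submanifold
of another target or by forgetting marked points.

\begin{thm}\label{comp_thm}
Let $(X,\om)$ be a compact symplectic manifold, $A\in H_2(X;\Z)-\{0\}$, and $g,k\ge0$.
If a family $(J_t)_{t\in[0,1]}$ of $\om$-tame almost complex structures is continuous in $C^0$
and bounded in $C^1$, then the space
$$\bigcup_{t\in[0,1]}\{t\}\times\Mp_{g,k}(X,A;J_t)$$
is compact: every sequence in it has a subsequence that Gromov-converges to one of its elements.
\end{thm}

For example, in a limit of maps with smooth domains, a ghost attached at an ordinary cusp
or joining two simply tangent branches has genus at most one.
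A ghost joining $m$ immersed branches with distinct tangent lines has genus at most $\binom{m-1}2$.

The topological type of the plane curve $\pi\circ v$ is a complete invariant of the image of $v$,
and thus of $u$, under bi-Lipschitz homeomorphisms; see \cite[Corollary~5.2]{NP}.
By the next theorem, (a) is the best possible bound in terms of this type,
and the $C^1$-bound in Theorem~\ref{comp_thm} cannot be replaced by H\"older continuity of the family.

\begin{thm}\label{sharp_thm}
(1) Let $v$ be a simple holomorphic germ in $\C^2$ with $m$ branches and $1\le h\le\delta(v)-m+1$.
Some limit of holomorphic maps from smooth closed curves to $\bP^2$ has a ghost of genus $h$
whose germ is analytically isomorphic to~$v$.\\
(2) For every $\alpha\in(0,1)$, there is a $C^{0,\alpha}$-continuous family $(J_t)$ of tame almost complex
structures on a projective space, with $J_0$ standard, such that some limit of $J_t$-holomorphic maps
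with smooth domains violates~(a).
\end{thm}

For $g\ge2$, we do not obtain the exact closure of $\M^0_{g,k}(X,A;J)$.
Our conditions involve the genus of a ghost, but not its complex structure;
in genus two, the conditions of \cite{Ni} are finer.

\subsection{Some Geometric Implications}

For a $J$-holomorphic map $u$ from a nodal curve $\Si$, let $\wt\Si$ be the normalization of
the union of the nonconstant components.
A {\tt singular value} of $u$ is a point $y$ that has either a critical preimage or several preimages in $\wt\Si$.
We write $(u,y)$ for the germ of $u|_{\wt\Si}$ along all preimages of~$y$.
A stable map $b=[\Si,u]$ is {\tt simple} if it has finitely many singular values.
In this case, its {\tt planar arithmetic genus} is
$$\gpl(b)=1-\tfrac12\chi(\wt\Si)+\sum_y\dpl(u,y).$$

\begin{thm}\label{semi_thm}
Suppose $J_r\lra J$ in $C^0$, with bounded $C^1$-norms, and stable $J_r$-holomorphic maps $b_r$
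converge to a nonconstant simple stable map $b$.
For all large $r$, $b_r$ is simple and $\gpl(b_r)\le\gpl(b)$.
Furthermore, $\gpl(b)\ge g$ for every simple element $b$ of $\Mp_{g,k}(X,A;J)$.
\end{thm}

We next compare with the usual $\delta$-invariant.

\begin{crl}\label{delta_crl}
Let $b=[\Si,u]\in\Mp_{g,k}(X,A;J)$.\\
(1) If $\cC$ is a ghost, $u_{\cC}$ is simple of multiplicity $d$, and $v$ is any model for $u_{\cC}$, then
$$g(\cC)+m(\cC)-1\le\frac d2\,\delta(v)\le\binom{\delta(v)+1}2.$$
(2) If $J$ is integrable, $b$ is simple, and $u(\Si)$ is an irreducible curve of arithmetic genus $p$,
then $g\le\binom{p+1}2$.
\end{crl}

By Theorem~\ref{comp_thm}, part (2) applies to limits of $J_r$-holomorphic maps with $J_r$ not integrable.
For such limits, the arithmetic genus can indeed drop to the order of $\sqrt g$.

\begin{prp}\label{loss_prp}
Let $d\ge3$ and $\kappa,l\ge1$ be integers.
There are almost complex structures $J_r$ on $\bP^{d+2}$ converging in $C^l$ to the standard one
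and $J_r$-holomorphic maps from smooth curves of genus $\kappa\binom d2$ whose limit is simple
and has the following form.
Its image is a rational curve with a single singular point, which has $d$ smooth branches and satisfies
$$\delta\le(\kappa l+1)(d-1)-1.$$
These branches are joined by a ghost $\cC$ with $g(\cC)+d-1=\kappa\binom d2$.
\end{prp}

Taking $l=1$ and $\kappa\lra\infty$, we see that the coefficient $d/2$ in Corollary~\ref{delta_crl}
is optimal for every $d\ge3$; for $d=2$, this follows from Theorem~\ref{sharp_thm}.
Taking $\kappa=1$ and $d\lra\infty$, we see that the quadratic order of the bound in (2) is optimal
in every $C^l$-topology.
We have not determined the best coefficient of $p^2$; for $l=1$, it lies between $1/8$ and $1/2$.

Section~\ref{prelim_sec} expresses $\dpl$ as a mapping degree.
Section~\ref{adj_sec} establishes the local adjunction inequality.
Theorems~\ref{comp_thm} and~\ref{semi_thm} are proved in Section~\ref{comp_sec},
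and the remaining statements in Section~\ref{sharp_sec}.

\section{Preliminaries}\label{prelim_sec}

\subsection{Notation: Local Setting}

Let $U\subset\C^n$ be a bounded convex neighborhood of $0$ and $\om_0$ the standard symplectic form.
All almost complex structures on $U$ will satisfy
\begin{equation}\label{J_e}
|J-\I|\le\tfrac14\qquad\hbox{and}\qquad|\nabla J|\le M
\end{equation}
for a fixed $M$.
The constants below may depend on $U$ and $M$.
The real-linear map $\Psi(y)=\frac12(1-\I J(y))$ is invertible and $\Psi(y)J(y)=\I\Psi(y)$.
We use it to identify $(T_yU,J)$ with $\C^n$.
For a $J$-holomorphic map $u\!:S\lra U$, define
$$F_u\!:S\times S\lra\C^n,\qquad F_u(p,q)=\Psi\big(u(p)\big)\big(u(q)-u(p)\big).$$
A model $v$ for a germ $u$ now takes values in $\C^n$, and \eqref{model_e} becomes
\begin{equation}\label{model_e2}
F_u=F_v+o(|F_v|),\qquad\hbox{where}\quad F_v(p,q)=v(q)-v(p).
\end{equation}
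Letting $q\lra p$, we also obtain $\Psi(u)du=dv+o(|dv|)$.

Let $D$ be the disjoint union of $m$ closed unit discs and $D(\ep)=\{|z|\le\ep\}\subset D$.
Let $u\!:D\lra U$ represent a germ in $(U,J)$ at $0$, with $J(0)=\I$.

\begin{dfn}\label{conv_dfn}
Suppose $J_r\lra J$ uniformly and $u_r\!:S_r\lra U$ are $J_r$-holomorphic maps from compact nodal curves
with $m$ boundary circles.
The maps $u_r$ {\tt converge to the germ $u$} if there are $\ep_r\lra0$ and orientation-preserving
embeddings $\iota_r$ of $\{\ep_r\le|z|\le1\}\subset D$ onto node-free collars of $\partial S_r$ such that
$u_r\circ\iota_r\lra u$ in $C^1$ on compact sets not containing the origins and
$$\lim_{\ep\to0}\,\limsup_{r\to\infty}\,\sup_{S_r(\ep)}|u_r|=0,\qquad\hbox{where}\quad
S_r(\ep)=S_r-\iota_r\big(\{|z|>\ep\}\big).$$
\end{dfn}

We are free to shrink $D$, $S_r$, and $U$ in this definition.

We use Gromov compactness in the form of \cite[Theorem~1.1]{IS}.
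It applies to stable $J_r$-holomorphic maps from connected nodal curves of fixed arithmetic genus
and with a fixed number of boundary circles, which may be zero.
The images must lie in a compact set on which $J_r\lra J$ uniformly, the areas must be bounded,
and the boundary circles must have disjoint node-free collars with moduli bounded below.
A subsequence then converges to a stable $J$-holomorphic map, uniformly and,
away from the nodes, in $L^p_1$ for all~$p$.
If the $J_r$ are bounded in $C^1$, the Schauder estimates improve the latter to $C^1$-convergence.
In particular, the parts of the maps near a ghost $\cC$ of the limit $u$ converge to the germ $u_{\cC}$.
Their domains $S_r$ are connected and of arithmetic genus $g(\cC)$.

\subsection{The Planar $\delta$-Invariant as a Degree}

For a simple germ $u$ in $(U,J)$, let $Y(u)\subset\bP^{n-1}$ be the set of limits of the directions
$[F_u(p,q)]$ as $p$ and $q$ approach the origins.
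It is closed, contains the tangent lines of the branches, and equals $Y(v)$ for every model $v$.
The next lemma is essentially due to Brian\c con, Galligo, and Granger \cite{BGG}.

\begin{lmm}\label{cone_lmm}
If $u$ is a simple germ of multiplicity $d$ and $n\ge2$, then $Y(u)$ is contained in a union of at most
$d^2$ projective lines.
\end{lmm}

\Proof We can assume that $u=v$ is holomorphic.
Choose a linear function $\ell$ that does not vanish on any tangent line, and put $x=\ell\circ v$.
Let $T_j$ be the tangent vector of the $j$th branch with $\ell(T_j)=1$.
Given $p$ and $q$, with $q$ on this branch, lift the segment from $x(q)$ to $x(p)$ to a path
from $q$ to some point $p'$.
Since $dv/dx=T_j+o(1)$,
$$v(q)-v(p)=\big(x(q)-x(p)\big)\big(T_j+o(1)\big)+\big(v(p')-v(p)\big).$$
The pair $(p,p')$ lies on the analytic curve $x(p)=x(p')$, which has at most $d^2$ branches.
On each of them, $v(p')-v(p)$ either vanishes identically or has a limiting direction $T'\in\ker\ell$.
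Since $T_j\notin\ker\ell$, every limiting direction of $v(q)-v(p)$ lies in the span of $T_j$ and $T'$.\qed

A linear map $\pi=(\pi_1,\pi_2)\!:\C^n\lra\C^2$ is {\tt admissible} for a simple germ $u$ if
$\Lambda_\pi\equiv\bP(\ker\pi)$ is disjoint from $Y(u)$ and $\pi_1$ does not vanish on any tangent line of $u$.
In this case, $|\pi F_u|\ge c|F_u|$ near the origins for some $c>0$.
The admissible maps form an open set.
By Lemma~\ref{cone_lmm}, it contains a nonempty Zariski open set and so is connected.

Let $u\!:S\lra U$ be a $J$-holomorphic map from a smooth compact curve with boundary.
Put $W=S\times S$ and let $\Delta\subset W$ be the diagonal.
In a holomorphic coordinate, $\Psi(u)du=B(z)dz$ for a smooth $\C^n$-valued function $B$, and
\begin{equation}\label{diag_e}
F_u(z,w)=(w-z)\big(B(z)+O(|w-z|)\big).
\end{equation}
The second factor is Lipschitz.
Let $a_\pi$ be the $(1,0)$-form $\pi_1\Psi(u)du$.
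We call $\pi$ {\tt boundary-regular} for $u$ if $\pi F_u$ has no zeros on $\partial W-\Delta$
and $a_\pi$ has no zeros on $\partial S$.
By \eqref{diag_e}, $\pi_1F_u$ then vanishes near $\partial W\cap\Delta$ only on $\Delta$.
Thus, $\pi F_u(\partial W)$ does not contain $(0,\eta)$ for small $\eta>0$, and the Brouwer degree
$$\Deg_\pi(u)=\deg\big(\pi F_u,W,(0,\eta)\big)$$
is independent of such $\eta$.
It is a locally constant function of $\pi$.

\begin{lmm}\label{deg_lmm}
Let $u$ be a simple germ with $m$ branches, multiplicity $d$, and model $v$.
If $\pi$ is admissible for $u$ and $\ep$ is small, then $\pi$ is boundary-regular for $u|_{D(\ep)}$,
the zeros of $a_\pi$ in $D(\ep)$ have total index $d-m$, and
$$\Deg_\pi\big(u|_{D(\ep)}\big)=2\delta(\pi\circ v)+d-m.$$
In particular, $\delta(\pi\circ v)$ is the same for all models $v$ and all admissible $\pi$.
\end{lmm}

\Proof The claim about $a_\pi$ follows from $\Psi(u)du=dv+o(|dv|)$.
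Put $F^t=(1-t)F_v+tF_u$ for $t\in[0,1]$.
By \eqref{model_e2}, $|\pi F^t|\ge c|F_v|$ on $D(\ep)^2$ if $\ep$ is small.
Near the boundary of the diagonal, the direction of $F_v$ is close to a tangent line of $v$,
and so $|\pi_1F^t|\ge c|F_v|$ there.
Thus, $\pi$ is boundary-regular, and the degree can be computed from the holomorphic map $\pi F_v$.

Write $\pi\circ v=(x,x')$.
The degree counts the solutions of $x'(q)-x'(p)=\eta$ on the non-diagonal branches of the curve $x(p)=x(q)$.
This is the order of vanishing, as a function of $x$, of the product of the differences $x'(q)-x'(p)$
over all ordered pairs of distinct points in a fiber of~$x$.
The product is the discriminant of the Weierstrass polynomial of the plane curve $\pi\circ v$.
Its order is $\mu+d-1$, where $\mu=2\delta(\pi\circ v)-m+1$ is the Milnor number;
see \cite[Section~I.3]{GLS}.\qed

\subsection{Some Area Estimates}

\begin{lmm}\label{area_lmm}
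Let $u\!:S\lra U$ be a $J$-holomorphic map from a compact nodal curve with $m$ boundary circles,
and let $L$ be the length of $u|_{\partial S}$.
For every $y\in\C^n$,
$$\int_Su^*\om_0\le CL^2\qquad\hbox{and}\qquad\int_S\frac{u^*\om_0}{|u-y|}\le CL.$$
If $S$ is connected, the diameter of $u(S)$ is at most $CmL$.
\end{lmm}

\Proof The first bound follows from Stokes' theorem, since a primitive of $\om_0$ integrates
over a loop to at most the square of its length.
Put $\varrho=(|\cdot-y|^2+\tau^2)^{1/2}$ with $\tau>0$.
The eigenvalues of its Levi form lie between $1/4\varrho$ and $1/2\varrho$.
Thus, $\I\partial\bar\partial\varrho(\xi,J\xi)\ge c|\xi|^2/\varrho$ by \eqref{J_e}.
Since $|d\varrho|\le1$, Stokes' theorem gives the second bound as $\tau\lra0$.

Suppose $S$ is connected, $u$ is nonconstant, and $y\in u(S)$.
Let $E(t)>0$ be the $\om_0$-area of the part of $S$ mapped into the ball of radius $t$ around $y$.
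The first bound and the coarea formula give $E\le C(E')^2$ for almost all $t<\dist(y,u(\partial S))$.
Thus, $E(t)\ge ct^2$ for these $t$, and $y$ lies within $CL$ of $u(\partial S)$.
The last claim now follows from the connectedness of $u(S)$.\qed

\section{A Local Adjunction Inequality}\label{adj_sec}

\subsection{Summary and Setup}

A $J$-holomorphic map $u\!:S\lra U$ will be called {\tt reduced} if $S$ is smooth and compact,
$u$ is nonconstant on every component, and $u$ has finitely many singular values, none of them in $u(\partial S)$.
This section proves the following statement.

\begin{prp}\label{adj_prp}
Let $u\!:D\lra U$ represent a simple germ with $m$ branches and embed the complement of the origins into $U-\{0\}$.
Suppose the maps $u_r\!:S_r\lra U$ converge to the germ $u$ and the curves $S_r$ are smooth,
with no closed components.
For all large $r$, the map $u_r$ is reduced and
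\begin{equation}\label{adj_e}
2\sum_y\dpl(u_r,y)-\chi(S_r)\le2\dpl(u)-m.
\end{equation}
\end{prp}

For a reduced map $u\!:S\lra U$, let $W^*\subset W$ be the complement of the finitely many pairs $(p,q)$
such that $u(p)=u(q)$ is a singular value.
By \eqref{diag_e}, $[F_u]$ extends over the diagonal to a locally Lipschitz {\tt secant map}
$$s\!:W^*\lra\bP^{n-1}.$$
It is smooth outside of $\Delta$, and its restriction to $\Delta$ is the smooth map $[B]$.
We will identify the difference between the two sides of \eqref{adj_e} with the intersection number
$I_\pi(u)$ of $s$ with $\Lambda_\pi$, and then show that this number is nonnegative.
In the next two subsections, $n\ge3$.

\subsection{A Double Point Formula}

\begin{lmm}\label{double_lmm}
Let $u\!:S\lra U$ be reduced.
For almost every $\pi$ which is boundary-regular for $u$, the sets $s^{-1}(\Lambda_\pi)$ and $a_\pi^{-1}(0)$
are finite, and
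$$\Deg_\pi(u)=I_\pi(u)+2\sum_y\dpl(u,y)+\ind(a_\pi),$$
where $\ind(a_\pi)$ is the total index of the zeros of $a_\pi$.
\end{lmm}

\Proof By Lemma~\ref{cone_lmm} and Sard's theorem, almost every $\pi$ has the following properties.
It is admissible for the germs at all singular values.
The subspace $\Lambda_\pi$ is disjoint from $s(\Delta\cap W^*)$ and is transverse to $s$.
The zeros of $a_\pi$ at the non-critical points of $u$ are nondegenerate.
For a boundary-regular $\pi$, these properties imply the finiteness claims.
By \eqref{diag_e}, as $\eta\lra0$ the solutions of $\pi F_u=(0,\eta)$ can accumulate only at three kinds of points.

A point of $s^{-1}(\Lambda_\pi)$ is a nondegenerate zero of $\pi F_u$.
It contributes its sign as an intersection point, and so these points contribute $I_\pi(u)$ in total.

By Lemma~\ref{deg_lmm}, the pairs over a singular value $y$ contribute $2\dpl(u,y)$
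plus the total index of $a_\pi$ along $u^{-1}(y)$.

The remaining points are the pairs $(p,p)$ such that $p$ is a non-critical zero of $a_\pi$.
Take a coordinate $z$ centered at $p$ and put $t=w-z$.
Since $s(p,p)\notin\Lambda_\pi$, we have $\pi_2B(0)\ne0$.
Consider a box $|z|\le\tau$, $|t|\le\tau'$, with $\tau'\ll\tau\ll1$.
By \eqref{diag_e}, the linear homotopy from $\pi F_u$ to the map
$$(z,t)\lra\big(t\,\pi_1B(z),\,t\,\pi_2B(0)\big)$$
avoids $(0,\eta)$ on the boundary of the box if $\eta$ is small.
The degree of the last map at $(0,\eta)$ is the index of $a_\pi$ at $p$.\qed

\subsection{A Positivity Estimate}

Let $H$ be a smooth plurisubharmonic function on $\C^n-\{0\}$ such that
$H(\lambda\xi)=H(\xi)+\log|\lambda|^2$ for all $\lambda\in\C^*$.
Put $\alpha=\frac{\I}{4\pi}(\bar\partial-\partial)H$.
This one-form is $\C^*$-invariant, satisfies $|\alpha|\le C/|\xi|$, and integrates to $1$
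over each circle $\theta\lra e^{\I\theta}\xi$.
The form $d\alpha$ descends to a smooth semi-positive $(1,1)$-form $\varpi$ on $\bP^{n-1}$
representing the hyperplane class.

\begin{lmm}\label{pos_lmm}
There is a constant $C_H$, depending only on $H$, $U$, and $M$, with the following properties.
Let $u\!:S\lra U$ be reduced, with boundary length $L$.\\
(1) The multiplicity of $u$ at any $y\notin u(\partial S)$ is at most $C_H\big(L^2+L/\dist(y,u(\partial S))\big)$.\\
(2) If $s^*\varpi^2$ has compact support in $W^*$, then $\int_{W^*}s^*\varpi^2\ge-C_H(L^2+L^4)$.
\end{lmm}

\Proof Let $\sigma=s^*\varpi$.
Let $\beta_1$ and $\beta_2$ be the pullbacks of $u^*\om_0$ by the two projections $W\lra S$,
and put $\beta=\beta_1+\beta_2$.
Denote the complex structure of $W$ by $j$.
For a tangent vector $\xi=(\xi_1,\xi_2)$ at $(p,q)$,
$$dF_u(\xi)=\Psi(u(p))\big(du\,\xi_2-du\,\xi_1\big)+\big(d\Psi(du\,\xi_1)\big)\big(u(q)-u(p)\big).$$
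Since $|J(u(q))-J(u(p))|\le M|u(q)-u(p)|$, it follows that
$$\big|dF_u(j\xi)-\I\,dF_u(\xi)\big|\le C|F_u|\big(|du\,\xi_1|+|du\,\xi_2|\big).$$
Thus, $|\bar\partial s(\xi)|^2\le C\beta(\xi,j\xi)$ on $W^*-\Delta$.
Since $\varpi$ is a semi-positive $(1,1)$-form,
\begin{equation}\label{tame_e}
\sigma(\xi,j\xi)=\varpi\big(\partial s(\xi),\I\,\partial s(\xi)\big)
-\varpi\big(\bar\partial s(\xi),\I\,\bar\partial s(\xi)\big)\ge-K\beta(\xi,j\xi)
\end{equation}
for a constant $K$ depending only on $H$, $U$, and $M$.

(1) Let $y=u(p)\notin u(\partial S)$, and let $S_p$ be either $\{p\}\times S$ or $S\times\{p\}$.
The smooth map $F_u|_{S_p}$ vanishes precisely at the preimages of $y$.
At a preimage of order $\nu$, its leading Taylor term is $z^\nu T$ with $T\ne0$.
If $d_y$ is the multiplicity of $(u,y)$, Stokes' theorem therefore gives
\begin{equation}\label{slice_e}
d_y+\int_{S_p}\sigma=\int_{\partial S_p}F_u^*\alpha\le C\int_{\partial S}\frac{|du|}{|u-y|}\,.
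\end{equation}
By \eqref{tame_e} and Lemma~\ref{area_lmm}, $\int_{S_p}\sigma\ge-CKL^2$.
This proves the first claim.

(2) By \eqref{tame_e}, the four-forms $\sigma\wedge\beta_i+K\beta_1\wedge\beta_2$ are nonnegative,
and so they can be integrated slice by slice.
By \eqref{slice_e} and Lemma~\ref{area_lmm}, $\sigma\wedge\beta_i$ is thus integrable and
$$\int_W\sigma\wedge\beta_i\le C\int_{q\in\partial S}\bigg(\int_S\frac{u^*\om_0}{|u-u(q)|}\bigg)|du(q)|\le C'L^2.$$
A real two-form on $\C^2$ which is nonnegative on complex lines has nonnegative square.
Indeed, it equals $\gamma+\phi+\bar\phi$, with $\gamma$ semi-positive of type $(1,1)$ and $\phi$ of type $(2,0)$,
and its square is $\gamma^2+2\phi\wedge\bar\phi$.
By \eqref{tame_e}, we conclude that
$$0\le\int_W(\sigma+K\beta)^2\le\int_W\sigma^2+4KC'L^2+2K^2\bigg(\int_Su^*\om_0\bigg)^2.$$
The second claim now follows from Lemma~\ref{area_lmm}.\qed

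\subsection{Proof of Proposition~\ref{adj_prp}}

(1) For each $\ep>0$ and all large $r$, the map $u_r$ is an immersion on $S_r-S_r(\ep)$,
and each value taken there has only one preimage in $S_r$.
This is immediate from Definition~\ref{conv_dfn} and the assumption on $u$.
Let $Z\subset S_r$ be the set of points whose image has another preimage.
Passing to a model, we see that each point of $S_r$ has a punctured neighborhood which is either contained in $Z$
or disjoint from~$Z$.
The set of accumulation points of $Z$ is therefore open and closed.
It does not meet $\partial S_r$ and so is empty.
Since the critical points of $u_r$ are isolated as well, $u_r$ is reduced.
Its singular values approach $0$ as $r\lra\infty$.

(2) Suppose \eqref{adj_e} fails for infinitely many $r$, and pass to this subsequence.
We first arrange for the number of singular values to be bounded.
Each singular value has $\dpl\ge1$, and $\chi(S_r)\le m$.
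Thus, \eqref{adj_e} still fails if the sum is restricted to a suitable set $Q_r$
of at most $\dpl(u)+1$ singular values.

The interior of $S_r$ is an open Riemann surface.
It therefore admits a holomorphic embedding $e_r$ into $\C^3$ and a holomorphic function $f_r$
with zero set $u_r^{-1}(Q_r)$.
For $c_r>0$ and $N_r\ge1$, the map
$$u_r'=\big(u_r,\;c_rf_r^{N_r},\;c_rf_r^{N_r}e_r\big)\!:S_r(1/2)\lra U\times\C^4$$
is $(J_r\oplus\I)$-holomorphic and has no singular values outside of $Q_r\times\{0\}$.
Let $v$ be a model for $(u_r,y)$ with $y\in Q_r$.
The holomorphic maps $(v_i(w)-v_i(z))/(w-z)$ and $v_j(w)-v_i(z)$, with $i\ne j$,
have no zeros near the origin, except possibly the origin itself.
By the Nullstellensatz, their norms are bounded below by a power of $|z|+|w|$.
Thus, $(v,0)$ is a model for the germ of $u_r'$ at $(y,0)$ if $N_r$ is large, and $\dpl$ is unchanged.
If $c_r\lra0$ fast enough, the maps $u_r'$ converge to the germ $(u,0)$.
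We replace $u_r$ by $u_r'$ and $U$ by its product with a ball.
Now $n\ge3$, the number of singular values is bounded, and \eqref{adj_e} still fails.

(3) By (1) of Lemma~\ref{pos_lmm}, with $H=\log|\xi|^2$, the multiplicities at the singular values are bounded.
By Lemma~\ref{cone_lmm}, the sets $Y(u_r,y)$ are then contained in a bounded number of projective lines.
Pass to a subsequence along which these lines converge.
Choose a surjective map $\pi^0$, admissible for $u$, such that $\Lambda_{\pi^0}$ is disjoint from the limiting lines.
If $\tau>0$ is small, the closed tubular neighborhood
$$\cN=\big\{[\xi]\in\bP^{n-1}\!:|\pi^0\xi|^2\le3\tau|\xi|^2\big\}$$
of $\Lambda_{\pi^0}$ is disjoint from $Y(u)$ and, for large $r$, from $Y(u_r,y)$ for all singular values $y$.

Let $\psi\!:\R\lra\R$ be a smooth convex function equal to $\max(t,0)$ for $|t|\ge1$, and put
$$H(\xi)=\log\big(\tau|\xi|^2\big)+\psi\bigg(\log\frac{|\pi^0\xi|^2}{\tau|\xi|^2}\bigg).$$
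This regularized maximum is smooth and plurisubharmonic on $\C^n-\{0\}$.
Outside of a compact subset of the interior of $\cN$, the associated form $\varpi$ is pulled back from $\bP^1$,
and so $\varpi^2=0$ there.
Since $\varpi^2$ represents the Poincar\'e dual of $\Lambda_{\pi^0}$, it is a Thom form for $\cN$.
We fix $H$, and thus the constant $C_H$, before choosing $\ep$.

(4) Take $\ep$ small enough for Lemma~\ref{deg_lmm} to apply to $u$ and $\pi^0$.
We also require that the length $L$ of $u|_{\partial D(\ep)}$ satisfy $C_H(L^2+L^4)<1$,
that the secant directions of $u|_{D(\ep)}$ stay away from $\cN$,
and that its tangent directions stay away from $\bP(\ker\pi_1^0)$.
From now on, we restrict $u$ to $D(\ep)$ and $u_r$ to $S_r(\ep)$.
For large $r$, this does not change either side of \eqref{adj_e}.

Let $D^\vee$ be obtained from $D(\ep)$ by identifying the origins.
Define $\varphi_r\!:S_r(\ep)\lra D^\vee$ to be $\iota_r^{-1}$ outside of $S_r(2\ep_r)$,
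to send $S_r(\ep_r)$ to the origin, and to interpolate radially in between.
The maps $\varphi_r$ and $\varphi_r\times\varphi_r$ preserve the relative fundamental classes, and
\begin{equation}\label{unif_e}
F_{u_r}-F_u\circ(\varphi_r\times\varphi_r)\lra0\qquad\hbox{uniformly.}
\end{equation}
By the $C^1$-convergence, the boundary of the diagonal has a fixed neighborhood on which the secant directions of $u_r$
avoid $\cN$ and $\bP(\ker\pi_1^0)$ for all large $r$.
On the rest of the boundary of $S_r(\ep)^2$, \eqref{unif_e} shows that these directions avoid $\cN$
and that $|\pi^0F_{u_r}|\ge2\eta_0$ for some $\eta_0>0$ independent of $r$.
Thus, $\pi^0$ is boundary-regular for $u_r$, and $\Deg_{\pi^0}(u_r)$ can be computed at the fixed value $(0,\eta_0)$.
By \eqref{unif_e} and Lemma~\ref{deg_lmm},
$$\Deg_{\pi^0}(u_r)=\Deg_{\pi^0}(u)=2\dpl(u)+d-m,$$
where $d$ is the multiplicity of $u$.

(5) Fix a large $r$ and take $\pi$ as in Lemma~\ref{double_lmm} for $u_r$, very close to $\pi^0$.
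The forms $a_\pi$ of $u_r$ and $u$ have the same winding numbers along the boundary.
By Lemma~\ref{deg_lmm} and the Poincar\'e--Hopf theorem, the form $a_\pi$ of $u_r$ thus has total index
$$(d-m)+\chi(D)-\chi(S_r)=d-\chi(S_r).$$
Lemma~\ref{double_lmm} now gives
\begin{equation}\label{defect_e}
I_\pi(u_r)=\big(2\dpl(u)-m\big)-\Big(2\sum_y\dpl(u_r,y)-\chi(S_r)\Big).
\end{equation}
By (3) and (4), the preimage of $\cN$ under the secant map $s$ of $u_r$ is a compact subset of the interior of $W^*$.
Since $\varpi^2$ is a Thom form, $I_\pi(u_r)=\int s^*\varpi^2$.
By (2) of Lemma~\ref{pos_lmm} and the choice of $\ep$, this integer is greater than $-1$.
Thus, \eqref{defect_e} is nonnegative, contrary to the assumption that \eqref{adj_e} fails.\qed

\section{Completion of Proof of Theorem~\ref{comp_thm}}\label{comp_sec}

\subsection{Independent Branches}

The next proposition shows that condition (b) of Definition~\ref{main_dfn} is closed in every genus.
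We rescale at the largest scale on which the maps differ from a union of coordinate axes.

\begin{prp}\label{indep_prp}
Suppose the maps $u_r\!:S_r\lra U$ converge to a germ $u$ whose $m$ branches have linearly independent
derivatives at the origins.
If the curves $S_r$ are connected of arithmetic genus $g$ and all ghosts of the maps $u_r$ satisfy (b), then $g=0$.
\end{prp}

\Proof After shrinking the discs, $u$ is as in Proposition~\ref{adj_prp}.
Contracting unstable constant components, we can assume that each $u_r$ is stable.
We argue by induction on $m$.

(1) If $m=1$, then $\dpl(u)=0$.
By Proposition~\ref{adj_prp}, applied to $\wt S_r$, the curve $\wt S_r$ is a disc
and $u_r$ has no singular values for large $r$.
Thus, $S_r$ consists of this disc and of ghosts, each attached at one non-critical point.
These ghosts have genus zero by (b), and so $g=0$.

(2) Let $m\ge2$ and suppose $g>0$.
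Choose complex-linear coordinates $x_1,\ldots,x_n$ so that $u_i(z)=ze_i+O(|z|^2)$,
where $e_i$ is the $i$th basis vector, and shrink $U$ to retain \eqref{J_e}.
Put $\tau=1/2m$.
We call a real two-plane {\tt $i$-flat} if it is the image of a real-linear map $\C\lra\C^n$
within $\tau$ of $x\lra xe_i$.
The sum of $i$-flat planes with distinct indices $i$ is direct.

Fix a small $\ep_0>0$ and cut $S_r$ along the circle $|x_i\circ u_r|=\ep_0$ in its $i$th collar, for each $i$.
We call $\rho>0$ {\tt good for $r$} if for each $i$ there are $c_i\in\C$ with $|c_i|+\rho<\ep_0$
and a node-free collar of the $i$th boundary circle such that $x_i\circ u_r$ maps this collar diffeomorphically onto
$$\big\{x\in\C\!:|x|\le\ep_0,~|x-c_i|\ge\rho\big\}$$
and the expression $U_i(x)$ for $u_r$ in this coordinate satisfies $|dU_i-e_i\,dx|\le\tau$.
The $m$ collars are disjoint, since their tangent planes are different.
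The closure $S_r'$ of their complement is connected and has arithmetic genus $g$.
By Lemma~\ref{area_lmm},
\begin{equation}\label{inner_e}
\hbox{diam}\,u_r(S_r')\le C\rho\qquad\hbox{and}\qquad\int_{S_r'}u_r^*\om_0\le C\rho^2.
\end{equation}
Let $\rho_r$ be the infimum of the numbers that are good for $r$.
By Definition~\ref{conv_dfn}, $\rho_r\lra0$.

(3) We claim that $\rho_r>0$.
Otherwise, fix $r$ and take a sequence of good numbers tending to $0$.
By \eqref{inner_e}, along a subsequence the curves $S_r'$ eventually lie in every neighborhood
of one connected component $\cC$ of a fiber of $u_r$.
Since $g>0$, $\cC$ is a ghost of genus $g$.
Every compact annulus in a small punctured disc attached to $\cC$ eventually lies in one of the collars.
The index $i$ of this collar is determined by the tangent planes, and so depends only on the disc.
Thus, $x_i\circ u_r$ is injective on the union of the punctured discs of index $i$,
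and their tangent lines at the centers are $i$-flat.
The local degree of $x_i\circ u_r$ at such a center is, up to sign, the vanishing order of the branch.
Hence there is at most one disc of each index, and it is immersed.
The derivatives of the branches at $\cC$ are therefore independent, which contradicts~(b).

(4) For each $r$, choose a good $\rho\le2\rho_r$, with its collars, and a point $y_r\in u_r(S_r')$.
Note that $\rho/3$ is not good.
Near any point other than $0$, the tangent planes of $u_r$ are $i$-flat for a single $i$ when $r$ is large.
Since $\partial S_r'$ has both $1$-flat and $2$-flat tangent planes, \eqref{inner_e} implies that $y_r\lra0$.
Thus, $c_i=x_i(y_r)+O(\rho)\lra0$ as well.

The maps $v_r=(u_r-y_r)/\rho$ are holomorphic for the structures $J_r(y_r+\rho\,\cdot)$,
which converge to $\I$ in $C^1$ on compact sets.
On the collars, they are given by the uniformly bi-Lipschitz maps
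$$x\lra\big(U_i(c_i+\rho x)-y_r\big)/\rho,\qquad|x|\ge1.$$
We apply Gromov compactness to the part of $v_r$ bounded by the circles $|x|=3$,
using \eqref{inner_e}, and the Arzel\`a--Ascoli theorem to the collars.
A subsequence converges to a stable holomorphic map
$$v\!:\Gamma-\{P_1,\ldots,P_m\}\lra\C^n,$$
where $\Gamma$ is a closed connected nodal curve of arithmetic genus $g$.
A node-free punctured neighborhood of $P_i$ is identified with $\{|x|>1\}$.
On it, $x_i\circ v=x+\hbox{const}$ and $v$ has linear growth.
Thus, $v=T_ix+O(1)$ near $P_i$ for some $T_i\in\C^n$.

(5) We claim that $T_i=e_i$.
On the $i$th collar of $S_r$, put
$$G=\Psi_r(y_r)(u_r-y_r),\qquad\ell=x_i\circ G,\qquad\theta=\frac1{2\pi\I}\,G\,\frac{d\ell}{\ell^2}\,,$$
where $\Psi_r$ is associated with $J_r$.
Since $\Psi_r(y_r)\lra1$, there is a constant $R>1$ such that $|G|\le C|x-c_i|$ and $|\ell|\ge|x-c_i|/2$
wherever $|x-c_i|\ge R\rho$.
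By \eqref{J_e}, $|\bar\partial G|\le C|G||dG|$ with respect to the complex structure of $S_r$.
Thus, $d\theta=dG\wedge d\ell/2\pi\I\ell^2$ is bounded by $C/|x-c_i|$ times the area form of the $x$-plane.
For a fixed small $\ep$, Stokes' theorem gives
$$\bigg|\oint_{|x-c_i|=\ep}\theta-\oint_{|x-c_i|=R\rho}\theta\,\bigg|\le C\ep.$$
As $r\lra\infty$, the first integral tends to the corresponding integral for $u_i$, which is $e_i+O(\ep)$.
The form $\theta$ is unchanged when $G$ is rescaled, and so the second integral tends to $T_i$.
Letting $\ep\lra0$ proves the claim.

(6) By (5), for each $i\le m$ the function $x_i\circ v$ has just one pole on $\Gamma$, a simple pole at $P_i$.
It is therefore an isomorphism from the normalization of the component $\Gamma_i$ containing $P_i$ to $\bP^1$
and is constant on all other components.
In particular, $\Gamma_i$ is a smooth rational curve and lies on no cycle of the dual graph.
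Every nonconstant component is one of the $\Gamma_i$.
It follows that $g$ is the sum of the genera of the ghosts of~$v$.

The branches at a ghost $\cC$ of $v$ lie on distinct components.
The form $dx_i$ is nonzero on the derivative of a branch on $\Gamma_i$ and vanishes on the derivatives of the other branches.
Thus, these derivatives are independent and $m(\cC)\le m$.
If $m(\cC)<m$, the inductive assumption applied to the maps $v_r$ near $\cC$ gives $g(\cC)=0$.
By stability, no ghost then has $m(\cC)=1$.

Since $g>0$, some ghost $\cC$ has $m(\cC)=m$.
The curve $\Gamma$ then consists of $\cC$ and $m$ distinct components $\Gamma_i$, each with a single node.
By (5), $v$ maps $\Gamma_i-\{P_i\}$ isomorphically onto a line parallel to $\C e_i$.
Since $v_r\lra v$ in $C^1$ away from $\cC$, the number $\rho/3$ is good for large $r$.
This is a contradiction.\qed

\subsection{Proofs of Theorems~\ref{comp_thm} and~\ref{semi_thm}}

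Let $u$ be a nonconstant pseudo-holomorphic map from a compact connected nodal curve $S$
of arithmetic genus $g$ with $m\ge0$ boundary circles.
We count each node that does not lie on a ghost as a ghost $\cC$ with $g(\cC)=0$ and $m(\cC)=2$;
it satisfies (a) automatically.
Computing the Euler characteristic of a smoothing of $S$, we find that
$$2g-2+m=2\sum_{\cC}\big(g(\cC)+m(\cC)-1\big)-\chi(\wt S).$$
The $\delta$-invariant of a union of plane curve germs is at least the sum of their $\delta$-invariants.
Thus, if $u$ has finitely many singular values and all its ghosts satisfy (a), then
\begin{equation}\label{euler_e}
2g-2+m\le2\sum_y\dpl(u,y)-\chi(\wt S).
\end{equation}

{\it Proof of Theorem~\ref{comp_thm}:}
Let $b_r\in\Mp_{g,k}(X,A;J_{t_r})$.
After passing to a subsequence, $t_r\lra t$ and $b_r$ converges to a stable $J_t$-holomorphic map $[\Si,u]$.
Let $\cC$ be a ghost of $u$ and $m=m(\cC)$.
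The parts $u_r\!:S_r\lra U$ of $b_r$ near $\cC$ converge to the germ $u_{\cC}$,
and their ghosts satisfy (a) and (b).
By Proposition~\ref{indep_prp}, $\cC$ satisfies (b).
If $u_{\cC}$ is not simple, (a) holds by definition.
Otherwise, Proposition~\ref{adj_prp} applies to $\wt S_r$, which has no closed components by Lemma~\ref{area_lmm}.
Combining it with \eqref{euler_e}, we obtain
$$2g(\cC)-2+m\le2\sum_y\dpl(u_r,y)-\chi(\wt S_r)\le2\dpl(u_{\cC})-m.$$
This is (a).\qed

{\it Proof of Theorem~\ref{semi_thm}:}
Let $Q\subset X$ be the finite set consisting of the singular values of $b$ and the images of its nodes.
Away from $Q$, the maps $b_r$ converge in $C^1$ to an embedding.
The corresponding parts of the domains thus have the same Euler characteristic and yield no singular values.
Near each point of $Q$, we apply Proposition~\ref{adj_prp} to the normalization of the nonconstant part of $b_r$.
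Adding up the inequalities \eqref{adj_e} gives the first claim.
The second is the $m=0$ case of \eqref{euler_e}.\qed

\section{Sharpness of the Bounds}\label{sharp_sec}

\subsection{Proof of Corollary~\ref{delta_crl}}

Part (1) of the corollary follows from (a) and the next lemma.
Part (2) follows from the lemma, the last claim of Theorem~\ref{semi_thm},
and the superadditivity of the function $p\lra\binom{p+1}2$.

\begin{lmm}
A simple holomorphic germ $v$ of multiplicity $d$ satisfies $2\dpl(v)\le d\,\delta(v)$ and $d\le\delta(v)+1$.
\end{lmm}

\Proof Let $d_i$ be the multiplicity of $v_i$ and $\mathcal R\subset\bigoplus_i\C\{z_i\}$ the local ring of the image.
The second inequality holds because $\mathcal R\subset\C+\bigoplus_iz_i^{d_i}\C\{z_i\}$.
Let $\pi$ be admissible, write $\pi\circ v=(x,x')$, and choose the coordinates so that $x=z_i^{d_i}$.
If $I_{ij}$ is the intersection number of the plane branches $\pi\circ v_i$ and $\pi\circ v_j$, then
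\begin{equation}\label{sum_e}
2\dpl(v)=\sum_i\Big(2\dpl(v_i)+\sum_{j\ne i}I_{ij}\Big).
\end{equation}

(1) We first show that $2\dpl(v_i)\le d_i\delta(v_i)$.
For a $d_i$th root of unity $\zeta$, let $n_\zeta$ be the order of $v_i(\zeta z)-v_i(z)$.
By admissibility, it is also the order of $x'(\zeta z)-x'(z)$.
The roots with $n_\zeta>a$ form a group, which decreases with $a$; let $e_a$ be its order.
By the discriminant formula in the proof of Lemma~\ref{deg_lmm},
$$2\dpl(v_i)=\sum_{\zeta\ne1}(n_\zeta-1)=\sum_{a\ge1}(e_a-1).$$
Call $a\ge1$ {\tt missing} if $e_a$ does not divide $a$.
No function pulled back by $v_i$ vanishes to a missing order, and so at most $\delta(v_i)$ integers are missing.
Each of them contributes at most $d_i-1$ to the last sum.
If $a$ is not missing, the $e_a-1$ integers immediately below $a$ are missing.
These blocks of integers are disjoint.
Thus, the remaining terms add up to at most $\delta(v_i)$, as needed.

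(2) Let $\mathcal I\subset\mathcal R$ be the ideal of the $i$th branch.
For $j\ne i$, let $o_j$ be the least order on the $j$th branch of an element of $\mathcal I$. Then
$$\delta(v)=\delta(v_i)+\dim\Big(\bigoplus_{j\ne i}\C\{z_j\}\Big)\Big/\mathcal I\ge\delta(v_i)+\sum_{j\ne i}o_j.$$
The number $I_{ij}$ is the order, for $q$ on the $j$th branch, of the product of the $d_i$ differences
$x'(q)-x'(p)$, where $p$ lies on the $i$th branch and $x(p)=x(q)$.
For $f\in\mathcal I$, each difference satisfies
$$|x'(q)-x'(p)|\ge c|v(q)-v(p)|\ge c'|f(q)|.$$
Thus, $I_{ij}\le d_io_j$.
Together with (1), this bounds the $i$th summand in \eqref{sum_e} by $d_i\delta(v)$.\qed

\subsection{Proofs of Theorem~\ref{sharp_thm} and Proposition~\ref{loss_prp}}

{\it Proof of (1) of Theorem~\ref{sharp_thm}:}
We use classical facts about plane curve singularities; see \cite[Sections~I.2, II.1, II.2]{GLS}.
By finite determinacy and Bertini's theorem, there is a plane curve $\Gamma$ of large degree
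whose only singularity is isomorphic to $v$.
We can assume that the curves of this degree induce a versal deformation of the singularity.
A generic perturbation of the parametrization $v$ consists of $m$ discs with $\delta(v)$ nodes in total,
and any two of the discs meet.
By openness of versality, these nodes can be smoothed independently.
We smooth $h+m-1$ of them, including $m-1$ nodes that connect the discs.

This gives plane curves converging to $\Gamma$ whose normalizations are connected.
The part of each normalization over a fixed small ball around the singular point is connected,
of genus $h$, and has $m$ boundary circles.
The convergence is smooth away from the singular point.
Thus, a stable limit consists of the normalization of $\Gamma$ and a ghost of genus $h$
joining its $m$ branches.\qed

The two remaining statements come from a single construction.
Fix integers $d\ge3$, $\kappa\ge1$, and $N\ge2$.
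For a large real number $R$, let $\Si_R$ be the smooth compactification of the affine curve
$$y^d=x^{\kappa d}(1+x)+e^{-3\kappa dR}.$$
The right-hand side has $\kappa d+1$ simple roots.
Thus, $\Si_R$ has one point at infinity and is of genus $\kappa\binom d2$.
Let $\gamma\!:\R\lra[0,1]$ be a smooth function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
$$\gamma_R(x)=\gamma\big(\!-\!R^{-1}\log|x|\big),\qquad\zeta=y/x^\kappa,\qquad
w_j=\gamma_R(x)\,x^N\zeta^j\quad\hbox{for}~~0\le j\le d-1.$$
The functions $w_j$ are smooth on the affine curve and meromorphic for $|x|>e^{-R}$.
We thus obtain a smooth map
$$u_R=[1,x,y,w_0,\ldots,w_{d-1}]\!:\Si_R\lra\bP^{d+2}.$$

We now view $x$, $y$, and $w=(w_j)$ as coordinates on $\C^{d+2}$ and define smooth compactly supported functions
$$\psi_j=\frac{\partial\gamma_R}{\partial\bar x}\,x^N\zeta^j\,\gamma\big(|\zeta|^2/4\big)\,\gamma\big(|w|^2\big).$$
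Let $J_R$ be the almost complex structure whose $(1,0)$-forms are spanned by $dx$, $dy$, and the forms $dw_j-\psi_j\,d\bar x$.
It extends to $\bP^{d+2}$ by the standard structure.
On the part of $\Si_R$ where $e^{-2R}\le|x|\le e^{-R}$, we have $|\zeta|\le2$ and $|w|\le1$.
Thus, $u_R$ is $J_R$-holomorphic.
The derivatives of $\gamma_R$ of order $a\ge1$ are $O(R^{-1}|x|^{-a})$.
Each differentiation of a function of $\zeta$ contributes a factor of at most $C|x|^{-\kappa}$. Hence
$$|\nabla^a\psi_j|\le C_aR^{-1}|x|^{N-1-\kappa a}\qquad\forall~a\ge0.$$
It follows that $J_R$ converges to the standard structure in $C^l$ if $N-1\ge\kappa l$.
It converges in $C^{0,\alpha}$ if $N-1\ge\kappa\alpha$.
To see this, use the $a=1$ bound for two points at distance at most $|x|^\kappa/2$,
where $|x|$ is the larger of the two values, and the $a=0$ bound otherwise.
In both cases, $J_R$ is tamed by the Fubini--Study form for large $R$.

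Away from $x=0$, the maps $u_R$ converge to the map $u\!:\bP^1\lra\bP^{d+2}$ given by
$$x=\zeta^d-1,\qquad y=x^\kappa\zeta,\qquad w_j=x^N\zeta^j.$$
The part of $\Si_R$ over a small disc $|x|\le\ep$ is connected, has $d$ boundary circles, and carries all of the genus.
Its image shrinks to the origin as $R\lra\infty$ and $\ep\lra0$.
Thus, a stable limit consists of $u$ and a ghost $\cC$ attached at the $d$ points $\zeta^d=1$, with
$$g(\cC)+d-1=\kappa\binom d2.$$

{\it Proof of Proposition~\ref{loss_prp}:}
Take $N=\kappa l+1$.
Since $\zeta=w_1/w_0$, the map $u$ is an embedding on the affine part away from $x=0$.
It is also an embedding near infinity, because $w_{d-1}$ has the pole of highest order and $w_{d-2}/w_{d-1}=1/\zeta$.
The functions $1,\zeta,\ldots,\zeta^{d-1}$ form a $\C\{x\}$-basis for the normalization $\wt{\mathcal R}$
of the local ring $\mathcal R$ of the image at the origin.
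Thus, $\mathcal R$ contains $\C\{x\}+x^N\wt{\mathcal R}$, which has codimension $N(d-1)$ in $\wt{\mathcal R}$.
It also contains $y$, which does not lie in this subspace.
Hence $\delta\le N(d-1)-1$.\qed

{\it Proof of (2) of Theorem~\ref{sharp_thm}:}
Take $\kappa\ge2/(1-\alpha)$ and $N=\kappa-1$.
The structures $J_R$, parametrized by a multiple of $1/R$, form a $C^{0,\alpha}$-continuous family
starting at the standard structure.
The $d$ branches of $u_{\cC}$ are graphs over the $x$-axis, and the difference of any two of them
vanishes to order exactly $N$. Thus,
$$\dpl(u_{\cC})=(\kappa-1)\binom d2<\kappa\binom d2=g(\cC)+m(\cC)-1,$$
and (a) fails.\qed

\end{document}
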